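\documentclass[a4paper,oneside,11pt]{article}

\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\theoremstyle{remark}
\newtheorem{rk}[de]{Remark}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\sltwo}{\mathfrak{sl}_2}

\title{An alternative for subgroups of $\Out(F_N)$, and homomorphisms from rank one lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every homomorphism from a lattice in $\mathrm{Sp}(n,1)$ ($n\ge 2$) or in $F_4^{-20}$ to $\Out(F_N)$ has finite image. This extends a theorem of Bridson and Wade \cite{BW11} to all simple Lie groups with property (T). We deduce it from a new alternative: either a subgroup of $\Out(F_N)$ is virtually abelian, or its actions on the nilpotent quotients of $F_N$ have Zariski closures of unbounded dimension.
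\end{abstract}

\section*{Introduction}

Fix $N\ge 2$. For $c\ge 1$, let $\mathfrak{n}_c$ be the rational Malcev Lie algebra of the largest $c$-step nilpotent quotient of the free group $F_N$. The quotient $O_c:=\Aut(\mathfrak{n}_c)/\exp(\ad\,\mathfrak{n}_c)$ is a linear algebraic group over $\mathbb{Q}$, with $O_1=\mathrm{GL}_N$, and there is a natural homomorphism $\rho_c:\Out(F_N)\to O_c(\mathbb{Q})$. Given a subgroup $\Gamma\subseteq\Out(F_N)$, we write $G_c(\Gamma)$ for the Zariski closure of $\rho_c(\Gamma)$. Our aim is to establish the following alternative, and to use it to determine which simple Lie groups contain a lattice with an infinite outer action on a free group.

\begin{theo}\label{alternative}
Every subgroup $\Gamma\subseteq\Out(F_N)$, finitely generated or not, either
\begin{itemize}
\item is virtually abelian, or
\item satisfies $\dim G_c(\Gamma)\to+\infty$ as $c\to+\infty$.
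\end{itemize}
\end{theo}

All the growth in the second case comes from unipotent radicals, and this has a cohomological consequence.

\begin{theo}\label{cohomology}
Every infinite subgroup $\Gamma\subseteq\Out(F_N)$ has a finite-dimensional real representation $V$ such that $H^1(\Gamma;V)\neq 0$.
\end{theo}

\begin{theo}\label{lattices}
Let $\Gamma$ be a lattice in $\mathrm{Sp}(n,1)$ with $n\ge 2$, or in $F_4^{-20}$. Then every homomorphism $\Gamma\to\Out(F_N)$ has finite image.

More generally, this holds for every irreducible lattice in a connected semisimple Lie group with finite center and no compact factor which is not locally isomorphic to any $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$.
\end{theo}

The two exceptions are necessary, as $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$ contain lattices that surject onto $\mathbb{Z}$ \cite{Mil76,Kaz77}. Theorem \ref{lattices} also shows that every extension $1\to F_N\to E\to\Gamma\to 1$ of such a lattice is virtually a direct product. Cocompact lattices in $\mathrm{Sp}(n,1)$, $n\ge 2$, are therefore linear hyperbolic groups that never occur as the quotient in a hyperbolic extension of a free group, as studied in \cite{DT18}.

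The proof of Theorem \ref{alternative} takes place in the pro-$p$ completion $P$ of $F_N$. If the dimensions stay bounded and $\Gamma$ is not virtually solvable, then for a suitable prime $p$, the closure of $\Gamma$ in $\Out(P)$ is a $p$-adic Lie group containing a local copy of $\mathrm{SL}_2(\Zp)$. In particular this closure contains unipotent elements, even when $\Gamma$ has none. We show that no such copy exists (Theorem \ref{sl2}). Semisimplicity allows us to compute the Jordan type of a unipotent element on the Alexander module of an invariant homomorphism $v:P\to\Zp$ from its action on homology. We do this computation twice, in $P$ and in a subgroup of index $p$. Comparing the answers shows that the Jordan type depends only on $v$ modulo $p$, and this leads to a contradiction.

In higher rank, Theorem \ref{lattices} is due to Bridson and Wade \cite{BW11}. Their proof rests on Handel and Mosher's alternative \cite{HM09}, which Horbez reproved and extended to all subgroups \cite{Hor16}. Further proofs and generalizations are given in \cite{Hae20,GHL22}. These arguments use the fact that higher rank lattices have no interesting actions on hyperbolic spaces, so they do not apply in rank one. Property (T) alone is no obstruction either, since $\Out(F_N)$ has it for $N\ge 6$ \cite{KKN21}. To our knowledge the rank one case was open. For mapping class groups, the higher rank statement goes back to \cite{KM96,FM98}, and Yeung obtained the rank one statement using harmonic maps to Teichm\"uller space \cite{Yeu03}.

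Several of our ingredients have a history. The action of $\Out(F_N)$ on nilpotent quotients was studied by Bass and Lubotzky \cite{BL94}, and Zariski closures such as $G_c(\Gamma)$ are central in Hain's work \cite{Hai97}. Cantat and Xie use $p$-adic closures to constrain birational actions of lattices \cite{CX18}. Proposition \ref{linearization} adapts the classical formal linearization of semisimple actions \cite{GS68}, and Litt linearizes Galois actions on completed group algebras in \cite{Lit18}. Proposition \ref{prym} is an analogue, for unipotent elements, of Gasch\"utz's formula for the homology of a finite cover \cite{Gas54}.

\section{Review}

\subsection{Free pro-$p$ groups and their Lie algebras}\label{sec-prop}

Let $p$ be a prime, and let $P$ be a free pro-$p$ group of finite rank $d\ge 2$, with basis $x_1,\dots,x_d$. Homomorphisms of profinite groups are assumed continuous. Abelianizations and products of ideals are taken in the topological sense. We refer to \cite{DDMS99} and \cite[Part I, Chapter IV]{Ser92} for background.

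Setting $X_i=x_i-1$ identifies the completed group algebra $A:=\Zp[[P]]$ with the algebra $\Zp\langle\langle X_1,\dots,X_d\rangle\rangle$ of noncommutative power series. Let $I_A$ be its augmentation ideal. We let
\begin{displaymath}
R:=\varprojlim_j\,(A/I_A^j)\otimes\Qp=\Qp\langle\langle X_1,\dots,X_d\rangle\rangle,
\end{displaymath}
with augmentation ideal $I_R$. The profinite group $\Aut(P)$ acts on $A$ and on $R$. We will use the following elementary fact.

\begin{itemize}
\item[$(\ast)$] Over any field, a nonzero homogeneous noncommutative polynomial of positive degree cannot commute with both $X_1$ and $X_2$.
\end{itemize}

Let $L\subseteq R$ be the closed Lie subalgebra generated by the elements $\log x_i$. By the Baker--Campbell--Hausdorff formula, it contains $\log g$ for all $g\in P$. Hence it does not depend on the basis, and $\Aut(P)$ acts faithfully on it. It is the completion $\prod_{j\ge 1}L_j$ of the free Lie algebra on the span $L_1$ of the $\log x_i$. We put $L^j:=\prod_{i\ge j}L_i=L\cap I_R^j$. The quotient $L/L^2$ is canonically isomorphic to
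\begin{displaymath}
H:=P^{\mathrm{ab}}\otimes\Qp.
\end{displaymath}
Identifying $H$ with $L_1$, every $g\in\mathrm{GL}(H)$ extends to a graded automorphism $\ell(g)$ of $L$. Every continuous automorphism of $L$ extends to $R$, and for $z\in L$ the extension of $\exp(\ad\,z)$ is the conjugation by $\exp z$.

\paragraph*{The filtration of $\Out(L)$.}
Let $\Aut(L)$ be the group of continuous automorphisms of $L$, let $\Inn(L):=\exp(\ad\,L)$, and let $\Out(L):=\Aut(L)/\Inn(L)$. For $j\ge 1$, let $\Aut^j(L)$ be the subgroup acting trivially on $L/L^{j+1}$, and let $U^j$ be its image in $\Out(L)$. We have $\Aut^j(L)/\Aut^{j+1}(L)\cong\mathrm{Hom}(H,L_{j+1})$, and $(\ast)$ gives $\Inn(L)\cap\Aut^j(L)=\exp(\ad\,L^j)$. It follows, using completeness of $L$ for the first assertion, that $\bigcap_j U^j=\{1\}$ and
\begin{displaymath}
U^j/U^{j+1}\cong W_j:=\mathrm{Hom}(H,L_{j+1})/\ad(L_j).
\end{displaymath}
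The conjugation action of $\Out(L)$ on $W_j$ factors through the natural representation of $\mathrm{GL}(H)=\Out(L)/U^1$.

The natural homomorphisms $\Out(P)\to\Out(L)/U^j$ are continuous. If $P$ is the pro-$p$ completion of $F_N$, then $\Out(L)/U^c=O_c(\Qp)$, and we obtain a continuous extension of $\rho_c$ to $\Out(P)$, which we still denote by $\rho_c$. The same description over $\mathbb{Q}$ shows that the kernel of $O_c\to O_{c'}$ is unipotent whenever $c\ge c'$.

The next lemma is well known (compare \cite{BL94}). We include a proof.

\begin{lemma}\label{injective}
The map $\Out(P)\to\Out(L)$ is injective. If $P$ is the pro-$p$ completion of $F_N$, then the map $\Out(F_N)\to\Out(P)$ is also injective.
\end{lemma}

\begin{proof}
Suppose that $\phi\in\Aut(P)$ acts on $L$ as $\exp(\ad\,z)$ with $z\in L^j$. The degree $j$ term $z_j$ of $z$ is a Lie polynomial in the $X_i$, and $\phi(x_i)-x_i\equiv[z_j,X_i]$ modulo $I_R^{j+2}$. Hence $[z_j,X_i]$ has coefficients in $\Zp$ for all $i$. So does $z_j$: otherwise, clearing denominators and reducing modulo $p$ would contradict $(\ast)$.

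By the theorem of Magnus and Witt, there is an element $g_j$ in the $j$-th term of the lower central series of $P$ with $\log g_j\equiv z$ modulo $L^{j+1}$. After composing $\phi$ with the conjugation by $g_j^{-1}$, we may thus assume that $z\in L^{j+1}$. We iterate this process. The product of the $g_j$ converges in $P$, and $\phi$ is the conjugation by its limit.

Non-conjugate elements of $F_N$ remain non-conjugate in some finite $p$-quotient \cite[Proposition I.4.8]{LS77}. So an automorphism of $F_N$ that becomes inner in $P$ preserves every conjugacy class of $F_N$, and is therefore inner \cite{Gro74}.
\end{proof}

\subsection{$p$-adic Lie groups}

We use the following standard facts \cite[Part II, Chapter V]{Ser92}. Closed subgroups of Lie groups over $\Qp$ are Lie groups, and continuous homomorphisms between such groups are analytic. Every homomorphism between their Lie algebras is the derivative of a homomorphism defined on an open subgroup. If $\pi$ is a continuous finite-dimensional representation of a $p$-adic Lie group $K$ over $\Qp$, and $X\in\mathrm{Lie}(K)$, then $\pi(\exp(p^mX))=\exp(p^m\,d\pi(X))$ for all large $m$. A vector killed by $\mathrm{Lie}(K)$ is fixed by an open subgroup.

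\begin{lemma}\label{whitehead}
Let $K$ be a compact $p$-adic Lie group with semisimple Lie algebra, and let $V$ be a continuous finite-dimensional representation of $K$ over $\Qp$. Then every continuous cocycle $K\to V$ is a coboundary.
\end{lemma}

\begin{proof}
The cocycle defines a continuous representation of $K$ on $V\oplus\Qp$ that preserves the affine hyperplane $V\times\{1\}$. By Weyl's complete reducibility theorem, some vector in this hyperplane is killed by $\mathrm{Lie}(K)$. Its $K$-orbit is finite, and the barycenter of this orbit is fixed by $K$.
\end{proof}

\subsection{Solvable subgroups and lattices}

\begin{theo}[Bestvina--Feighn--Handel \cite{BFH04}, Alibegovi\'c \cite{Ali02}]\label{solvable}
Every solvable subgroup of $\Out(F_N)$ is finitely generated and virtually abelian.
\end{theo}

The following vanishing theorem is due to Margulis in higher rank \cite{Mar91}. In rank one it relies on Corlette's superrigidity theorem \cite{Cor92} and on Raghunathan's work on first cohomology \cite{Rag65}. The general statement is proved by Starkov.

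\begin{theo}[Starkov \cite{Sta02}]\label{vanishing}
Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group with finite center and no compact factor, which is not locally isomorphic to any $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$. Then $H^1(\Gamma;V)=0$ for every finite-dimensional real representation $V$ of $\Gamma$.
\end{theo}

\section{Linearization and Alexander modules}

An \emph{$\sltwo$-extension} is a pair $(E,P)$, where $E$ is a profinite group, $P$ is a closed normal subgroup which is free pro-$p$ of finite rank $d\ge 2$, and $E/P$ is a $p$-adic Lie group with Lie algebra $\sltwo(\Qp)$. We keep the notation of Section \ref{sec-prop} for $P$. Every $\phi\in E$ acts by conjugation on $P$, and hence on $A$, $R$ and $L$. We write $\phi_*$ for its action on $H$.

\begin{prop}\label{linearization}
Let $(E,P)$ be an $\sltwo$-extension. There is a linear section $h\mapsto\widetilde{h}$ of the projection $L\to H$ with the following property. Every $\phi\in E$ acts on $L$ as $\exp(\ad\,z)\circ\phi^{\mathrm{lin}}$ for some $z\in L$, where $\phi^{\mathrm{lin}}$ is the automorphism of $L$ that sends $\widetilde{h}$ to $\widetilde{\phi_*h}$ for all $h\in H$.
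\end{prop}

\begin{proof}
Let $K:=E/P$. We compare two homomorphisms $K\to\Out(L)$: the natural one, denoted by $\rho$, and the one induced by $\phi\mapsto\ell(\phi_*)$, denoted by $\sigma$. We construct elements $\alpha_j\in\Aut^1(L)$ such that $\alpha_j^{-1}\rho\,\alpha_j$ agrees with $\sigma$ modulo $U^j$, starting from $\alpha_1=\mathrm{id}$.

Given $\alpha_j$, the map
\begin{displaymath}
b:g\mapsto\alpha_j^{-1}\rho(g)\,\alpha_j\,\sigma(g)^{-1}\bmod U^{j+1}
\end{displaymath}
is a continuous cocycle from $K$ to $W_j$. By Lemma \ref{whitehead}, there is $w\in W_j$ such that $b(g)=w-g\cdot w$ for all $g\in K$. Lift $w$ to $\beta\in\Aut^j(L)$. Then $\alpha_j^{-1}\rho\,\alpha_j$ agrees with $\beta\sigma\beta^{-1}$ modulo $U^{j+1}$, and we set $\alpha_{j+1}:=\alpha_j\beta$.

The sequence $(\alpha_j)$ converges to some $\alpha\in\Aut^1(L)$. Since $\bigcap_jU^j=\{1\}$, we have $\rho=\alpha\sigma\alpha^{-1}$ in $\Out(L)$. The section $\widetilde{h}:=\alpha(h)$ has the required property.
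\end{proof}

\paragraph*{Alexander modules.}
Let $v:P\to\Zp$ be a surjective homomorphism, with kernel $P_v$. We also write $v$ for the induced linear form on $H$, and $H_v\subseteq H$ for its kernel. The \emph{Alexander module} of $v$ is $M_v:=P_v^{\mathrm{ab}}$. Conjugation makes it a module over the completed group algebra of $P/P_v=\Zp$. We identify this algebra with $\Lambda:=\Zp[[T]]$, where $1+T$ corresponds to $1\in\Zp$. Any $\phi\in E$ that preserves $v$ acts $\Lambda$-linearly on $M_v$.

\begin{prop}\label{alexander}
Let $(E,P)$ be an $\sltwo$-extension, let $v:P\to\Zp$ be surjective, and let $\phi\in E$ preserve $v$. Then $M_v$ is a free $\Lambda$-module of rank $d-1$. In a suitable basis of $\Qp[[T]]\otimes_\Lambda M_v$, the matrix of $\phi$ is $\lambda B$, where $\lambda$ is a unit of $\Qp[[T]]$, and $B\in\mathrm{GL}_{d-1}(\Qp)$ is a matrix of the restriction of $\phi_*$ to $H_v$.
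\end{prop}

\begin{proof}
The homomorphism $v$ induces algebra maps $v_A:A\to\Lambda$ and $v_R:R\to\Qp[[T]]$, with kernels $J_A$ and $J_R$. Let $I(P_v)$ be the augmentation ideal of $\Zp[[P_v]]$. Then $J_A=I(P_v)\,\widehat{\otimes}_{\Zp[[P_v]]}\,A$, so $J_A/J_AI_A\cong I(P_v)/I(P_v)^2$. In other words, the map $g\mapsto g-1$ induces an isomorphism
\begin{displaymath}
M_v\cong J_A/J_AI_A.
\end{displaymath}
It commutes with $\phi$, and it carries the action of $\Lambda$ to left multiplication.

Choose the basis of $P$ so that $v(x_1)=1$ and $v(x_i)=0$ for $i\ge 2$. Then $J_A$ consists of the series all of whose monomials involve some $X_i$ with $i\ge 2$. The ideal $J_AI_A$ consists of the series all of whose monomials involve such an $X_i$ before their last letter. Hence $X_2,\dots,X_d$ form a basis of $J_A/J_AI_A$ over $\Lambda$. The same description holds in $R$, so
\begin{displaymath}
M_R:=J_R/J_RI_R=\Qp[[T]]\otimes_\Lambda M_v.
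\end{displaymath}

We now change variables. The map $v_R$ sends $\log x_i$ to $v(x_i)\log(1+T)$, and it kills $L^2$ because its target is commutative. For the section given by Proposition \ref{linearization}, we therefore have
\begin{equation}\label{log}
v_R(\widetilde{h})=v(h)\log(1+T)\qquad\text{for all }h\in H.
\end{equation}
Let $h_1,\dots,h_d$ be a basis of $H$ such that $v(h_1)=1$ and $h_2,\dots,h_d$ span $H_v$. Then $R=\Qp\langle\langle\widetilde{h}_1,\dots,\widetilde{h}_d\rangle\rangle$. By \eqref{log}, the map $v_R$ kills $\widetilde{h}_2,\dots,\widetilde{h}_d$, and sends $\widetilde{h}_1$ to a uniformizer of $\Qp[[T]]$. So the above description of $J_R$ and $J_RI_R$ also holds in these variables, and $\widetilde{h}_2,\dots,\widetilde{h}_d$ form a basis of $M_R$.

Write the action of $\phi$ as $\exp(\ad\,z)\circ\phi^{\mathrm{lin}}$. Equation \eqref{log} shows that $\phi^{\mathrm{lin}}$ preserves $v_R$, so it acts $\Qp[[T]]$-linearly on $M_R$. Its matrix in the basis $\widetilde{h}_2,\dots,\widetilde{h}_d$ is the matrix $B$ of $\phi_*$ in the basis $h_2,\dots,h_d$. Finally, let $u:=\exp z\in 1+I_R$. For all $y\in J_R$, we have $uyu^{-1}\equiv uy$ modulo $J_RI_R$. So $\exp(\ad\,z)$ acts on $M_R$ as multiplication by $\lambda:=v_R(u)$.
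\end{proof}

\section{Outer actions of $\mathrm{SL}_2(\Zp)$}

This section is devoted to the following statement, which is the heart of the paper.

\begin{theo}\label{sl2}
Let $P$ be a free pro-$p$ group of finite rank at least $2$, and let $K$ be an open subgroup of $\mathrm{SL}_2(\Zp)$. Then every continuous homomorphism $K\to\Out(P)$ has finite image.
\end{theo}

\paragraph*{Subgroups of index $p$.}
Fix a nonzero nilpotent element $e\in\sltwo(\Qp)$. It acts nilpotently in every finite-dimensional representation of $\sltwo(\Qp)$. Given an $e$-invariant subspace $V$ of such a representation and $k\ge 0$, we denote by $r_k(V)$ the rank of $e^k$ on $V$. In particular $r_0(V)=\dim V$.

Let $(E,P)$ be an $\sltwo$-extension, and let $P'$ be an open normal subgroup of index $p$ in $P$. It is free pro-$p$ of rank $p(d-1)+1$. Its normalizer $E'$ in $E$ is open and contains $P$. The map $E'/P'\to E/P$ has finite kernel and open image, so it is a local isomorphism. Hence $(E',P')$ is again an $\sltwo$-extension, and we identify the two Lie algebras.

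Let $H':=(P')^{\mathrm{ab}}\otimes\Qp$, and let $Q(P')$ be the kernel of the natural surjection $H'\to H$. The subspace of $P$-invariant vectors of $H'$ is $E'$-invariant, and it maps isomorphically onto $H$. We thus have a decomposition
\begin{equation}\label{transfer}
H'\cong H\oplus Q(P')
\end{equation}
of representations of $E'$, and hence of $\sltwo(\Qp)$.

\begin{prop}\label{prym}
Let $(E,P)$ be an $\sltwo$-extension, and let $v:P\to\Zp$ be a surjective homomorphism such that $v\circ e=0$ on $H$. Let $P':=v^{-1}(p\Zp)$. Then for all $k\ge 0$, we have
\begin{displaymath}
r_k(Q(P'))=(p-1)\,r_k(H_v).
\end{displaymath}
\end{prop}

\begin{proof}
Let $\phi\in E'$ be a lift of $\exp(p^me)\in E'/P'$, with $m$ so large that $\phi$ acts on $H'$, and hence on $H$, as the exponential of $p^me$. Then $\phi$ is unipotent on both spaces, and $(\phi_*-1)^k$ has rank $r_k(V)$ on every $e$-invariant subspace $V$. Moreover $\phi$ preserves $v$. It therefore also preserves the surjective homomorphism $v':=\frac{1}{p}v:P'\to\Zp$.

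The homomorphisms $v$ and $v'$ have the same kernel. So $M_{v'}$ is just $M_v$, with scalars restricted to the completed group algebra $\Lambda'\subseteq\Lambda$ of $p\Zp$. The ring $\Lambda$ is free of rank $p$ over $\Lambda'$. Denoting by $\mathbb{K}$ and $\mathbb{K}'$ the fraction fields of $\Lambda$ and $\Lambda'$, we get $[\mathbb{K}:\mathbb{K}']=p$ and
\begin{displaymath}
\mathbb{M}:=\mathbb{K}\otimes_\Lambda M_v=\mathbb{K}'\otimes_{\Lambda'}M_{v'}.
\end{displaymath}

We first apply Proposition \ref{alexander} to $(E,P)$ and $v$. After extending scalars from $\mathbb{K}$ to $\Qp((T))$, the matrix of $\phi$ on $\mathbb{M}$ becomes $\lambda B$, with $B$ unipotent. The scalar $\lambda$ is the trace of $\phi$ divided by $d-1$, so it belongs to $\mathbb{K}$. Ranks are unchanged by extension of scalars. Hence $\phi-\lambda$ is a nilpotent endomorphism of $\mathbb{M}$, and
\begin{displaymath}
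\mathrm{rank}_{\mathbb{K}}\,(\phi-\lambda)^k=r_k(H_v).
\end{displaymath}
Applying Proposition \ref{alexander} to $(E',P')$ and $v'$, we similarly find $\lambda'\in\mathbb{K}'$ such that $\phi-\lambda'$ is nilpotent, and
\begin{displaymath}
\mathrm{rank}_{\mathbb{K}'}\,(\phi-\lambda')^k=r_k(H'_{v'}).
\end{displaymath}

Each of $\lambda$ and $\lambda'$ is the unique eigenvalue of the $\mathbb{K}$-linear map $\phi$, so $\lambda=\lambda'$. As $[\mathbb{K}:\mathbb{K}']=p$, this gives $r_k(H'_{v'})=p\,r_k(H_v)$. On the other hand, the linear form $v'$ is a multiple of the pullback of $v$ to $H'$. So \eqref{transfer} restricts to a decomposition $H'_{v'}\cong H_v\oplus Q(P')$, and the proposition follows.
\end{proof}

\paragraph*{Jordan blocks.}
The left-hand side in Proposition \ref{prym} depends only on the reduction of $v$ modulo $p$. This is a strong constraint on the right-hand side.

\begin{lemma}\label{blocks}
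Let $(E,P)$ be an $\sltwo$-extension in which $e$ acts nontrivially on $H$. Let $k\ge 1$ be the largest integer such that $e^k\neq 0$ on $H$. Then
\begin{enumerate}
\item all Jordan blocks of $e$ on $H$ have size $k+1$, that is $\dim H=(k+1)\,r_k(H)$, and
\item every nonzero linear form $v$ on $H$ with $v\circ e=0$ satisfies $r_k(H_v)=r_k(H)-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y\subseteq H^*$ be the annihilator of the image of $e$, and let $Z\subseteq H^*$ be the annihilator of $\ker e^k$. Since $e^{k+1}=0$ and $e^k\neq 0$, we have $\{0\}\neq Z\subseteq Y$. Let $v\in Y$ be nonzero. If $v\in Z$, then $H_v$ contains $\ker e^k$, so $r_k(H_v)=r_k(H)-1$. If $v\notin Z$, then $H_v+\ker e^k=H$, so $r_k(H_v)=r_k(H)$.

Assume towards a contradiction that $Z\neq Y$. The group $\mathrm{Hom}(P,\Zp)$ is a lattice in $H^*$. Choose a primitive vector $v_1$ of this lattice in $Z$, and a vector $w$ of this lattice in $Y\smallsetminus Z$. Then $v_1$ and $v_2:=v_1+pw$ are surjective homomorphisms $P\to\Zp$ that lie in $Y$, and they define the same subgroup $P'$ of index $p$. Proposition \ref{prym} gives $r_k(H_{v_1})=r_k(H_{v_2})$. This is impossible, because $v_1\in Z$ and $v_2\notin Z$.

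So $Z=Y$, which proves the second assertion. The first follows as well, since $\dim Y$ is the number of Jordan blocks of $e$, and $\dim Z=r_k(H)$ is the number of those of size $k+1$.
\end{proof}

\paragraph*{End of the proof of Theorem \ref{sl2}.}
Let $E\subseteq K\times\Aut(P)$ be the fiber product of $K$ and $\Aut(P)$ over $\Out(P)$. As $P$ has trivial center, it embeds in $E$ as a closed normal subgroup with quotient $K$. So $(E,P)$ is an $\sltwo$-extension.

Assume that $e$ acts nontrivially on $H$. Let $k\ge 1$ be as in Lemma \ref{blocks}, and let $r:=r_k(H)$, so that $\dim H=(k+1)r$. Choose a surjective homomorphism $v:P\to\Zp$ with $v\circ e=0$, and let $P':=v^{-1}(p\Zp)$. By \eqref{transfer}, Proposition \ref{prym} and Lemma \ref{blocks}, we have
\begin{align*}
r_{k+1}(H')&=0,\\
r_k(H')&=r+(p-1)(r-1)>0,\\
\dim H'&=(k+1)r+(p-1)\big((k+1)r-1\big).
\end{align*}
So $k$ is also the largest integer such that $e^k\neq 0$ on $H'$, and
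\begin{displaymath}
\dim H'-(k+1)\,r_k(H')=(p-1)k>0.
\end{displaymath}
This contradicts Lemma \ref{blocks} applied to $(E',P')$.

Hence $e$ acts trivially on $H$, and so does the simple Lie algebra $\sltwo(\Qp)$. Some open subgroup $K_0\subseteq K$ therefore acts trivially on $H$. By Proposition \ref{linearization}, the image of $K_0$ in $\Out(L)$ is trivial. By Lemma \ref{injective}, so is its image in $\Out(P)$.
\qed

\section{Proof of Theorems \ref{alternative}, \ref{cohomology} and \ref{lattices}}

\paragraph*{Proof of Theorem \ref{alternative}.}
Let $\Gamma\subseteq\Out(F_N)$, and write $G_c:=G_c(\Gamma)$. The maps $G_{c+1}\to G_c$ are surjective, so $\dim G_c$ is nondecreasing. Assume that it is bounded. The kernels of these maps are unipotent, hence connected, so they are trivial for all $c$ larger than or equal to some $c_0$. Let $G:=G_{c_0}$, and let $\mathfrak{g}$ be its Lie algebra over $\mathbb{Q}$.

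Let $p$ be any prime, let $P$ be the pro-$p$ completion of $F_N$, and let $K$ be the closure of $\Gamma$ in $\Out(P)$. By continuity, we have $\rho_c(K)\subseteq G_c(\Qp)$ for all $c$. An element of $K$ killed by $\rho_{c_0}$ is thus killed by every $\rho_c$. Since $\bigcap_cU^c=\{1\}$, it is trivial by Lemma \ref{injective}. So $\rho_{c_0}$ identifies $K$ with a compact subgroup of $G(\Qp)$, and $K$ is a $p$-adic Lie group. By Lemma \ref{injective} again, $\Gamma$ embeds in $K$. If $\mathfrak{g}$ is solvable, it follows that $\Gamma$ is virtually solvable, and hence virtually abelian by Theorem \ref{solvable}.

It remains to rule out the case where $\mathfrak{g}$ is not solvable. In this case $\mathfrak{g}$ contains a nonzero semisimple subalgebra $\mathfrak{s}$. There is a number field over which $\mathfrak{s}$ contains an $\sltwo$-triple, and we choose the prime $p$ so that this field embeds in $\Qp$. Then $\mathfrak{g}_p:=\mathfrak{g}\otimes\Qp$ contains a copy of $\sltwo(\Qp)$.

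We claim that the Lie algebra $\mathfrak{k}\subseteq\mathfrak{g}_p$ of $K$ contains $[\mathfrak{g}_p,\mathfrak{g}_p]$. Indeed, $\mathfrak{k}$ is invariant under the adjoint action of $\Gamma$. By Zariski density it is invariant under $G$, so it is an ideal. The representation of $K$ on $\mathfrak{g}_p/\mathfrak{k}$ therefore has zero derivative, and it is trivial on an open subgroup of $K$. This subgroup contains a finite index subgroup of $\Gamma$, whose Zariski closure contains the identity component of $G$. So this component acts trivially on $\mathfrak{g}_p/\mathfrak{k}$, which proves the claim.

As $\sltwo(\Qp)$ is perfect, it embeds in $\mathfrak{k}$. This embedding is the derivative of a continuous homomorphism from an open subgroup of $\mathrm{SL}_2(\Zp)$ to $K\subseteq\Out(P)$. Its image is infinite, contradicting Theorem \ref{sl2}.
\qed

\begin{rk}
The two cases of Theorem \ref{alternative} exclude each other. A virtually abelian subgroup $\Gamma$ is virtually $\mathbb{Z}^r$ for some $r$, by Theorem \ref{solvable}. The identity component of $G_c(\Gamma)$ is then the product of a torus that embeds in $\mathrm{GL}_N$ and a vector group of dimension at most $r$.
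\end{rk}

\paragraph*{Proof of Theorem \ref{cohomology}.}
Let $\Gamma\subseteq\Out(F_N)$ be such that $H^1(\Gamma;V)=0$ for every finite-dimensional real representation $V$. We show that $\Gamma$ is finite.

Extensions of a representation $V_1$ by a representation $V_2$ are classified by the group $H^1(\Gamma;\mathrm{Hom}(V_1,V_2))$. So all finite-dimensional real representations of $\Gamma$ are completely reducible. Applying this to a faithful representation of $G_c(\Gamma)$, we see that $G_c(\Gamma)$ has no nontrivial normal unipotent subgroup. The map $G_c(\Gamma)\to\mathrm{GL}_N$ is therefore injective, and $\dim G_c(\Gamma)\le N^2$ for all $c$.

By Theorems \ref{alternative} and \ref{solvable}, the group $\Gamma$ is finitely generated and virtually abelian. If it were infinite, some finite index subgroup $\Gamma_0$ would surject onto $\mathbb{Z}$. Shapiro's lemma would then give $H^1(\Gamma;\mathbb{R}[\Gamma/\Gamma_0])\cong H^1(\Gamma_0;\mathbb{R})\neq 0$, a contradiction.
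\qed

\paragraph*{Proof of Theorem \ref{lattices}.}
Let $\Gamma$ be a lattice as in the statement, and let $\Delta$ be the image of a homomorphism $\Gamma\to\Out(F_N)$. For every finite-dimensional real representation $V$ of $\Delta$, the inflation map $H^1(\Delta;V)\to H^1(\Gamma;V)$ is injective, and its target vanishes by Theorem \ref{vanishing}. So $\Delta$ is finite by Theorem \ref{cohomology}.
\qed

\end{document}
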